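\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\dD}{\mathcal D}\newcommand{\oO}{\mathcal O}\newcommand{\pP}{\mathcal P}
\newcommand{\nN}{\mathcal N}\newcommand{\vV}{\mathcal V}\newcommand{\cC}{\mathcal C}
\newcommand{\bbC}{\mathbb C}\newcommand{\bbR}{\mathbb R}\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbP}{\mathbb P}\newcommand{\bbH}{\mathbb H}
\newcommand{\sA}{\mathsf A}\newcommand{\sB}{\mathsf B}\newcommand{\sE}{\mathsf E}
\newcommand{\hG}{\widehat\Gamma}\newcommand{\pt}{\mathrm{pt}}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\Ch}{Ch}
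\DeclareMathOperator{\Stab}{Stab}\DeclareMathOperator{\Amp}{Amp}\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\Bl}{Bl}\DeclareMathOperator{\Ree}{Re}\DeclareMathOperator{\Imm}{Im}

\begin{document}

\title{The noncommutative MMP and the D-equivalence conjecture for minimal fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that birational smooth projective fourfolds with nef canonical bundle, in particular birational Calabi--Yau fourfolds, are derived equivalent. This follows from the birational invariance, in dimension at most four, of a form of Halpern-Leistner's noncommutative minimal model program. We also obtain canonical semiorthogonal decompositions for all rational varieties of dimension at most four.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
A birational class of varieties can contain many minimal models. The D-equivalence conjecture of Bondal--Orlov and Kawamata \cite{BO,Kaw} predicts that the smooth ones have equivalent derived categories. Bridgeland proved this for threefolds \cite{Bri02}.

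Halpern-Leistner's \emph{noncommutative minimal model program} (NCMMP) suggests an approach in higher dimension \cite{HL}. Solutions of the quantum differential equation of $X$ should be the central charges of paths in $\Stab(X)$. These paths should break $\dD^b(X)$ into canonical pieces, one of which is the derived category of the minimal model. Karube constructed such paths for the blowup of a surface at a point, using the equation that counts only the exceptional curve \cite{Kar}. To compare two birational varieties one needs more, because a variety can be a blowup in several ways.

\begin{question}\label{question}
Is the NCMMP preserved by blowups and by blowdowns? Do two different blowdowns of one variety lead to the same decomposition up to mutation?
\end{question}

\subsection{Main results}
We answer Question \ref{question} in dimension at most four, and deduce the following.

\begin{thm}\label{thm:D}
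Let $X$ and $X'$ be birational smooth complex projective fourfolds with nef canonical bundles. Then $\dD^b(X)\cong\dD^b(X')$.
\end{thm}

We now describe the form of the NCMMP that we prove. Iritani attaches to $E\in\dD^b(X)$ a flat section $s_E(\tau,t)$ of the big quantum connection. Here $\tau$ is an algebraic cohomology class and $t=1/z$. The quantum central charge is $Z_{\tau,t}(E)=\int_Xs_E(\tau,t)$. We say that $X$ \emph{satisfies the NCMMP} if the following hold (see Definitions \ref{def:A} and \ref{def:B}).
\begin{enumerate}
\item[(A)] For $\tau$ near the large radius limit and all $|t|\ge1$, the charge $Z_{\tau,t}$ lifts to $\sigma(\tau,t)\in\Stab(X)$. This family extends the stability conditions at large volume, and $\|s_E\|\le C|Z(E)|$ for all semistable $E$, with one constant $C$.
\item[(B)] Let $t\to\infty$ along a generic ray, with $\tau$ generic. Then the exponential growth rate of the mass filters $\dD^b(X)$ by admissible subcategories, whose classes span the Stokes filtration.
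\end{enumerate}
The filtration in (B) gives a semiorthogonal decomposition with one component for each eigenvalue of quantum multiplication by the Euler field. We call these components the \emph{atoms} of $X$. We write $\At(X)$ for the multiset of their equivalence classes.

\begin{thm}\label{thm:main}
The following hold for smooth projective varieties of dimension at most four.
\begin{enumerate}
\item If $X$ satisfies the NCMMP, the decompositions for different $\tau$ and different rays are mutation-equivalent.
\item If $K_X$ is nef, then $X$ satisfies the NCMMP and $\At(X)=\{\dD^b(X)\}$.
\item If $Y$ satisfies the NCMMP, so does $Y\times\bbP^1$, and $\At(Y\times\bbP^1)=\At(Y)\sqcup\At(Y)$.
\item If $X$ and $X'$ are birational, then $X$ satisfies the NCMMP if and only if $X'$ does. If $Y$ satisfies it and $S\subset Y$ is smooth of codimension two, then $\At(\Bl_SY)=\At(Y)\sqcup\At(S)$.
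\end{enumerate}
\end{thm}

\begin{cor}\label{cor:rational}
Let $X$ be a smooth projective rational variety of dimension $n$, with $2\le n\le4$. Then $X$ satisfies the NCMMP. Each atom is the derived category of a smooth projective variety of dimension at most $n-2$ with nef canonical bundle. Moreover, $\dD^b(X)$ has a full exceptional collection in each of the following cases:
\begin{enumerate}
\item $n=3$ and $b_3(X)=0$;
\item the big quantum cohomology of $X$ is generically semisimple.
\end{enumerate}
\end{cor}

Case (2) is one implication of Dubrovin's conjecture for these varieties.

The main idea is a Hartogs phenomenon. A blowup $X\to Y$ provides paths to infinity only for K\"ahler classes near one face of the ample cone of $X$. However, the constant in the support property obeys a maximum principle. Bochner's tube theorem then spreads the paths over the whole ample cone, and in particular to the face of any other blowdown (Lemma \ref{lem:oneray}).

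The bound on the dimension is needed chiefly because the centers in a weak factorization must satisfy the NCMMP themselves. We obtain the decompositions from the growth of masses, and we do not claim that the paths are quasi-convergent in the sense of \cite{HLJR}. We also do not treat the relative statements of \cite{HL}.

\subsection{Relation to existing work}
Beyond dimension three, the D-equivalence conjecture was known for particular types of flops and for hyperk\"ahler varieties of the known deformation types; see \cite{BO,Kaw,MSYZ,DWZ}. To our knowledge it was open for Calabi--Yau fourfolds. The plan of deducing it from the NCMMP is due to Halpern-Leistner. Decompositions indexed by the quantum spectrum were conjectured by Kontsevich and by Sanda--Shamoto \cite{SaSh}, extending \cite{GGI}. The word ``atom'' comes from the cohomological theory of \cite{KKPY}. For surfaces, categorical atoms are constructed in \cite{ESS}. Paths as in the NCMMP were found for curves \cite{HL}, for blowups of surfaces \cite{Kar} and for some Fano varieties \cite{Zul,KRZ}.

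Section \ref{sec:large} rests on Li's construction of stability conditions \cite{Li}; see also \cite{Liu,LLL,Che}. Section \ref{sec:gluing} extends Karube's description of the gluing regions to higher dimension. Section \ref{sec:qde} uses the formal decomposition theorems of Iritani and Iritani--Koto \cite{Iri23,IK}. Their analytic refinement by a Riemann--Hilbert problem was proposed in \cite{IriICM}, and the extremal equation is studied in \cite{ShSh}. We include proofs of the auxiliary results in Sections \ref{sec:prelim}, \ref{sec:large} and \ref{sec:qde} because we need them in a specific form, without claiming priority for them.

\subsection{Notation and Convention}
Varieties are smooth, connected and projective over $\bbC$, and functors are derived. We write $N^*(X)$ for the ring of cycles with complex coefficients modulo numerical equivalence. If $\dim X\le4$, it is the algebraic part of cohomology \cite{Lie}. We use quantum cohomology only in this range.

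Stability conditions are numerical and have the support property on the whole numerical Grothendieck group $\Lambda$. The mass is denoted by $m$, and HN stands for Harder--Narasimhan. For $\gamma\in N^*(X)$ we write $Z(\gamma E)$ for the value of $Z$ on $\gamma\ch(E)$. The letters $C,c$ denote positive constants which may change from line to line.

\section{Preliminaries}\label{sec:prelim}

\subsection{Stability conditions}
A functor $\Phi$ between categories with slicings has \emph{amplitude in} an interval $I$ if $\Phi\pP(\phi)\subset\pP'(\phi+I)$ for all $\phi$. We use the following rule constantly:
\[
\Phi\text{ has amplitude }\ge a\iff\text{its right adjoint has amplitude }\le-a .
\]
The \emph{amplitude from $\sigma$ to $\sigma'$} is that of the identity functor. We recall three standard facts \cite{Bri07,Ike}.
\begin{itemize}
\item If $|Z'(E)-Z(E)|\le\eps|Z(E)|$ on $\sigma$-semistable objects and $\eps$ is small, then $Z'$ has a unique lift near $\sigma$. Phases and logarithms of masses change by $O(\eps)$. We call this lift a \emph{perturbation} of $\sigma$.
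\item Mass is subadditive in triangles.
\item Locally in $\Stab$, the semistable objects of bounded mass have finitely many classes. Hence the HN filtration of an object is piecewise constant along a real analytic path. Also, if $\sigma_k\to\sigma$ and $E_k$ is $\sigma_k$-semistable of bounded mass, then $E_k$ is $\sigma$-semistable for $k\gg0$.
\end{itemize}

\begin{lem}[cf.\ \cite{CP}]\label{lem:glue}
Let $\dD=\langle\dD_1,\dD_2\rangle$, with stability conditions on $\dD_1$ and $\dD_2$ such that $\Hom(\pP_1(\phi),\pP_2(\psi)[1])=0$ for $\phi>\psi$. Then the extension closures of $\pP_1(\phi)$ and $\pP_2(\phi)$ define a stability condition on $\dD$. The inclusions and the projections have amplitude $0$.
\end{lem}
\begin{proof}
The vanishing of morphisms is clear. Concatenate the HN filtrations of the two components of an object. By hypothesis, adjacent factors in the wrong order can be exchanged.
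\end{proof}

We call this stability condition \emph{glued}. It is glued \emph{with margin} if the hypothesis holds for all $\phi>\psi-1$.

\begin{lem}[cf.\ {\cite[Lemma 6.4]{Bri07}, \cite{FLZ}}]\label{lem:rigid}
Suppose that $\sigma$ and $\sigma'$ have the same central charge, and that the amplitude from $\sigma$ to $\sigma'$ is in $[a-1,1+a/2]$ for some $a\in[0,1]$. Then $\sigma=\sigma'$.
\end{lem}
\begin{proof}
Let $E\in\pP(\phi)$. Take a triangle $A\to E\to B$ with $A\in\pP'(\phi+a,\phi+1+a/2]$ and $B\in\pP'(\le\phi+a)$. Then $B\in\pP(\le\phi+1)$, so $A\in\pP(\phi-1+a/2,\phi]$. The two intervals give disjoint sectors for $Z(A)$, so $A=0$. Thus the amplitude is in $[-1,1]$. The same argument with $a=0$ shows that it is $\le0$. By symmetry it is $0$.
\end{proof}

\begin{lem}\label{lem:two}
Let $\sigma$ have central charge $Z^0+Z^1$, and let $0\le\vartheta<1/2$. Put $Z_\zeta=Z^0+\zeta Z^1$. Assume that $Z_\zeta(E)\ne0$ whenever $E$ is $\sigma$-semistable and $|\arg\zeta|<\pi(1-\vartheta)$. Then $Z_\zeta$ lifts to a family $\sigma_\zeta$ on this sector, with the following properties.
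\begin{enumerate}
\item Let $\Delta$ be an open disc or half-plane in the sector containing $1$ and $\zeta$. If $E$ is $\sigma_\zeta$-semistable, then $Z_\bullet(E)$ has no zero in $\Delta$.
\item If $\zeta=e^{i\pi\beta}$ with $|\beta|<1-2\vartheta$, the amplitude from $\sigma$ to $\sigma_\zeta$ lies between $0$ and $\beta$. On $\sigma_\zeta$-semistable objects, $|Z^1|\le|Z_\zeta|/\cos(\pi\beta/2)$. A $\sigma$-semistable object with $Z^0=0$ or $Z^1=0$ is $\sigma_\zeta$-semistable.
\end{enumerate}
\end{lem}
\begin{proof}
Let $Q$ be a Hermitian form in $(Z^0,Z^1)$ which is negative exactly when $-Z^0/Z^1\in\Delta$. Let $Q_0=C|Z^0+Z^1|^2-\|\cdot\|^2$ express the support property of $\sigma$. For $\zeta$ in a compact subset of $\Delta$ and small $\eps$, the form $Q+\eps Q_0$ is negative definite on $\ker Z_\zeta$. By \cite[Appendix A]{BMS} the family lifts, and this form stays nonnegative on semistable objects. Letting $\eps\to0$ gives (1).

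For (2) take $\Delta=\{\Ree(e^{-i\pi\beta/2}\zeta)>0\}$ and move along the chord from $1$ to $e^{i\pi\beta}$. All zeros lie on one side of this line, at distance at least $\cos(\pi\beta/2)$. This gives the inequality, and shows that phases move monotonically. The same argument for $Z^1+\zeta^{-1}Z^0$ gives the other bound on the amplitude. The last claim follows from these bounds, as $|\beta|<1$.
\end{proof}

\subsection{The maximum principle}
\begin{lem}\label{lem:max}
Let $\sigma_p$ be a holomorphic family of stability conditions. Let $g(p,v)$ be a continuous function on $\{v\in\Lambda_\bbC: Z_p(v)=1\}$ with convex sublevel sets in $v$. Put $g_E(p)=g(p,[E]/Z_p(E))$. For $\eps>0$ the function
\[
u_\eps(p)=\sup\{g_E(p)-\eps\log|Z_p(E)|: E\text{ is $\sigma_p$-semistable}\}
\]
is upper semicontinuous. The supremum is attained by a stable object $E$, and $u_\eps\ge g_E-\eps\log|Z(E)|$ near $p$. If all $g_E$ are plurisubharmonic, then so is $u_0$.
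\end{lem}
\begin{proof}
Only objects of bounded mass matter, which gives attainment and semicontinuity. The vector $[E]/Z(E)$ is a convex combination of the corresponding vectors of the stable factors of $E$, and these have smaller mass. Stable objects remain stable nearby. Hence $u_\eps$ satisfies the local submean inequality if the $g_E$ do. Finally let $\eps\to0$; the limit $u_0$ is continuous.
\end{proof}

Let $s(p)\colon\Lambda_\bbC\to V$ be a holomorphic family of isomorphisms onto a normed space, and let $Z_p=\ell\circ s(p)$ for a linear form $\ell$. A lift of $Z_p$ is \emph{$C$-bounded} if $\|s_E(p)\|\le C|Z_p(E)|$ for all semistable $E$.

\begin{prop}\label{prop:tube}
\begin{enumerate}
\item Take a continuous family, indexed by $[0,1]$, of closed holomorphic discs in the parameter space. Suppose that the first disc lifts, and that this lift extends to a $C$-bounded lift of all the boundaries. Then it extends to a $C$-bounded lift of all the discs.
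\item Let $B\subset\bbR^k$ be open and connected, with convex hull $B'$, and let $s$ be defined on $B'+i\bbR^k$. A $C$-bounded lift on $B+i\bbR^k$ extends to a $C$-bounded lift on $B'+i\bbR^k$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) By Lemma \ref{lem:max}, every disc that lifts is $C$-bounded. So the lift extends for a further time which is bounded below.

(2) Fix $C'>C$. The pairs $(p,\sigma)$, where $\sigma$ is a $C''$-bounded lift of $Z_p$ for some $C''<C'$, form a Riemann domain over $\bbC^k$. By the argument for (1) it satisfies the continuity principle, so its components are Stein \cite{DG}. Embed the relevant component as a closed submanifold of an affine space, and apply Bochner's tube theorem \cite[Theorem 2.5.10]{Hor} to the given section.
\end{proof}

\subsection{Quantum cohomology and quantum connections}
McLean bounded genus zero invariants by comparing them with those of projective space \cite{McL}. We need the following exponential bound for algebraic insertions. Its last step is a localization estimate of the kind used in \cite{IriConv}.

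\begin{prop}\label{prop:conv}
Fix a basis of $N^*(X)$ and a very ample class $H$. For basis elements $\alpha_i$ and $d\ge1$,
\[
\sum_{H\cdot\beta=d}|\langle\alpha_1,\dots,\alpha_m\rangle_{0,m,\beta}|\le m!\,C^{m+d}.
\]
\end{prop}
\begin{proof}
Embed $X\subset\bbP^N$ by $H$, with $X\ne\bbP^N$. Let $M=\overline M_{0,m}(\bbP^N,d)$, with universal curve $p$ and universal map $e$. Put $V_\natural=p_*e^*V$. Multiplication by the forms $x_idx_j-x_jdx_i$ embeds $\oO(k)_\natural$ as a subbundle of
\[
\vV_k=p_*(\omega_p\otimes e^*\oO(k+2))^{\oplus\binom{N+1}2}.
\]
The bundle $\vV_k$ is nef. Indeed, take a family over a complete curve. If its general fiber is irreducible, Kawamata--Viehweg vanishing on a resolution of the total space shows that $\vV_k$ has no line bundle quotient of negative degree. In general, after a finite base change, residues at the nodes exhibit $\vV_k$ as an extension of such bundles and of pullbacks of $\oO(k+2)$ by the nodes.

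Let $X$ be cut out by $a$ forms of degree $k$, with normal bundle $\nN\subset\oO(k)^a$. Embed the quotient $\nN'$ as a subbundle of some $\oO(k')^{a'}$. The moduli space $M_X\subset M$ of maps to $X$ is the zero scheme of a section of $\oO(k)^a_\natural\subset\vV:=\vV_k^a$. Its virtual class is the part of the expected dimension of $c(\nN_\natural)\cap s(M_X,M)$ \cite{Sie}. On $M_X$ the nef bundles $\mathcal Q=\vV/\nN_\natural$ and $\vV_{k'}^{a'}/\nN'_\natural$ add up, in K-theory, to the nef bundle
\[
\mathcal W=(\vV/\oO(k)^a_\natural)\oplus\vV_{k'}^{a'},
\]
which is defined on $M$. Let $D$ be the exceptional divisor of $\Bl_{M_X}M$. Then $\vV'=\vV/\oO(D)$ is nef, and $c(\vV)\cap s(M_X,M)$ is the pushforward of $D\cdot c(\vV')=c(\vV)-c(\vV')$.

Products of Schur classes of nef bundles have nonnegative degree on effective cycles \cite[\S8.3]{Laz}. We may take the $\alpha_i$ to be Chern monomials of globally generated bundles $G$. Each $G$ is a subbundle of a sum of copies of some $\oO(l)$, with nef quotient. So in such products $\alpha_i$ is dominated by a fixed polynomial $P(H)$ with positive coefficients. Put $s^+(V)=c(V^\vee)^{-1}$. Since $c(\nN_\natural)=c(\vV)/c(\mathcal Q)$, our sum is at most
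\[
\int_Dc(\vV')s^+(\mathcal Q)\prod\mathrm{ev}_i^*\alpha_i\le\int_Mc(\vV)s^+(\mathcal W)\prod\mathrm{ev}_i^*P(H).
\]

We estimate the last integral by torus localization \cite[Chapter 9]{CK}. Choose small complex weights, no three of them collinear. Averaging over their simultaneous rotations extracts the nonequivariant integral. On a fixed locus, $\vV$ and $\mathcal W$ are virtual sums of $O(d)$ characters of small weight, so the integrand is at most $C^{m+d}$. An edge of degree $d_e$ contributes at most $C^{d_e}$. Consider a vertex of valence $v$ with $m_v$ markings, whose edges have total degree $d_v$. It contributes at most
\[
C^{d_v+m_v}d_v^{\,v+m_v}\le C'^{\,d_v+m_v}(v-1)!\,m_v!.
\]
The factor $\prod(v-1)!/|\mathrm{Aut}|$ turns the sum over trees into a sum over plane trees. There are at most $C^d$ decorated plane trees. Summing $\prod m_v!$ over the distributions of the markings gives at most $2^{m+d}m!$.
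\end{proof}

Write $\tau=\sum\tau^{(k)}$ with $\tau^{(k)}\in N^k(X)$, and fix a norm for which this sum is orthogonal. By Proposition \ref{prop:conv}, the product $\star_\tau$ on $N^*(X)$ converges on a \emph{large radius neighborhood}
\[
U=\{\tau:\Ree\tau^{(1)}\in-\omega-\Amp(X),\ \|\tau^{(\ge2)}\|<\eps\}.
\]
Let $\mu$ act on $N^k(X)$ by $k-\dim X$. Put $\Ch=(2\pi i)^\mu\ch$ and $\sE=c_1(X)+\sum(1-k)\tau^{(k)}$. Following \cite{Iri09}, set
\[
s_E(\tau,t)=L(\tau,t)\,t^\mu t^{-c_1(X)}\hG_X\Ch(E),\qquad Z_{\tau,t}(E)=\int_Xs_E(\tau,t).
\]
Here $t$ lies on the universal cover of $\bbC^*$, and $L$ is the fundamental solution asymptotic to $e^{-t\tau}$ at the large radius limit. Thus
\begin{equation}\label{eq:qde}
\partial_\alpha s=-t\,\alpha\star_\tau s,\qquad\partial_ts=-\sE\star_\tau s+t^{-1}\mu s .
\end{equation}
The component $\tau^{(0)}$ only multiplies $s$ by $e^{-t\tau^{(0)}}$. With $r\cdot\tau=c_1(X)\log r+\sum r^{1-k}\tau^{(k)}$, we have
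\begin{equation}\label{eq:hom}
s_E(\tau,rt)=r^\mu s_E(r\cdot\tau,t),\qquad s_{E\otimes\mathcal L}(\tau,t)=s_E(\tau-2\pi ic_1(\mathcal L),t).
\end{equation}
By twisting with line bundles, we may therefore keep $\Imm\tau^{(1)}$ and $\arg t$ bounded in all estimates.

\section{Stability conditions at large volume}\label{sec:large}

\subsection{Large sequences}
\begin{defi}
Let $n=\dim X$. A sequence $\sigma_\nu$ of numerical pre-stability conditions on $X$ with $Z_\nu(\oO_x)\to1$ is \emph{large} if:
\begin{enumerate}
\item tensoring by a fixed very ample line bundle has amplitude $o(1)$;
\item there are line bundles $L_\pm$, depending on $\nu$, with $\phi^-(L_+)\ge-o(1)$ and $\phi^+(L_-[n])\le o(1)$.
\end{enumerate}
\end{defi}

\begin{lem}\label{lem:large}
Let $\sigma_\nu$ be large.
\begin{enumerate}
\item Tensoring by a fixed coherent sheaf has amplitude $\ge-o(1)$. The amplitude is $\ge0$ for $\nu\gg0$ if the sheaf is globally generated. It is $o(1)$ if the sheaf is locally free.
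\item If $\gamma\in N^*(X)$ has constant term $\gamma_0$, then $|Z(\gamma E)-\gamma_0Z(E)|\le o(1)\|\gamma\|m(E)$ for all $E$. In particular $\sigma_\nu\in\Stab(X)$ for $\nu\gg0$.
\item Suppose that the amplitude in the definition is $O(\delta_\nu)$. Then $|Z(e^DE)-Z(E)|\le C\delta_\nu\|D\|m(E)$ for $D\in N^1(X)$ with $\delta_\nu\|D\|\le1$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) A sheaf is a direct summand of a long truncation of a resolution by sums of powers of the ample line bundle. If it is globally generated, the first term can be taken trivial. For vector bundles, use the adjoint rule.

(2) Let $E$ be semistable and put $y(V)=Z(E\otimes V)/Z(E)$. Let $V$ be globally generated of rank $r$. Then $V^{\otimes k}$ is a quotient of $\oO^{r^k+n}$. By (1), both $y(V^{\otimes k})$ and $r^k+n-y(V^{\otimes k})$ have argument $o(1)$. So the polynomial $k\mapsto y(V^{\otimes k})/r^k$, of degree at most $n$, is bounded by $2(n+1)$ for $0\le k\le k_\nu$, where $k_\nu\to\infty$. Its nonconstant coefficients therefore tend to $0$, and $y(V)\to r$. Such bundles span $N^*(X)$. The support property follows because the forms $Z(\gamma\,\cdot)$ span the dual of $\Lambda_\bbC$.

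(3) If $V$ is a line bundle, the Koszul complex of $\oO^{n+1}\to V^{\otimes k}$ shows that we may take $k_\nu=c/\delta_\nu$. Hence $y(c_1(V)^j)=O(\delta_\nu^j)$. Now polarize.
\end{proof}

By (2), if $\gamma_\nu$ is bounded with constant term $1$, then $Z_\nu(\gamma_\nu\,\cdot)$ lifts to a large sequence of perturbations.

Let $i\colon X\to P$ be a closed embedding. If tensoring by $i_*\oO_X$ has amplitude $\ge0$, a stability condition on $P$ \emph{restricts} to $X$, in such a way that $i_*$ has amplitude $0$ \cite[Corollary 2.2.2]{Pol}. Then $i^*$ has amplitude $\ge0$ and $i^!$ has amplitude $\le0$. So large sequences restrict to large sequences.

\subsection{Projective bundles}
Let $\pi\colon P\to S$ be the bundle of lines in a rank two bundle $\nN$, with $\nN^\vee$ globally generated. Put $E_k=\pi_*(E(-k))$ and
\begin{equation}\label{eq:Zw}
Z_w(E)=(1-w)Z(E_0)+wZ(E_1).
\end{equation}
We say that a family $\sigma_{\nu,w}$ is \emph{large as $\Imm w\to\infty$ slowly} if $\sigma_{\nu_k,w_k}$ is large whenever $0\le\Ree w_k\le1$, $\Imm w_k\to\infty$ and $\nu_k$ grows fast enough.

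\begin{lem}\label{lem:P1}
Take a large sequence on $S$. Then $Z(E_0)+e^\lambda Z(E_1)$ lifts for $\Imm\lambda<\pi$, and the lift is glued for $\Imm\lambda\le0$. For $\Imm\lambda\le\pi-\delta$, semistable objects satisfy
\[
m(E_0)+|e^\lambda|m(E_1)\le C_\delta|Z(E_0)+e^\lambda Z(E_1)|.
\]
Setting $e^\lambda=w/(1-w)$ gives lifts $\sigma_w$ of $Z_w$ for $w\in\bbH\cup(0,1)$. For fixed $w\in\bbH$, the following hold up to errors $o(1)$:
\begin{enumerate}
\item tensoring by $\oO(1)$ carries $\sigma_w$ to $\sigma_{w+1}$, and has amplitude in $[0,1/(\pi\Imm w)]$ for $\sigma_w$;
\item $F\mapsto\pi^*F(k)$ has amplitude $\frac1\pi\arg(k+1-w)$.
\end{enumerate}
In particular $\sigma_w$ is large as $\Imm w\to\infty$ slowly. If $\nN$ is trivial, the lifts exist for every $\sigma\in\Stab(S)$, and (1) and (2) hold without errors.
\end{lem}
\begin{proof}
The functors $E_1$ and $E_0$ are the projections for the decomposition with embeddings $\pi^*(F\otimes\det\nN^\vee)(-1)[1]$ and $\pi^*F'$. The $\mathrm{Ext}^1$ between these objects is $\Hom(F\otimes\nN^\vee,F')$. So Lemma \ref{lem:glue} applies for $\Imm\lambda\le0$. Lemma \ref{lem:two}, with $\vartheta=0$ and any real $\lambda$ as base point, gives the remaining lifts, the estimate, and (2) for $k=0,-1$. It also shows that the amplitude from $\sigma_{1/2}$ to $\sigma_w$ is in $\frac1\pi[\arg(1-w),\arg w]$.

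Let $\sigma_w^+$ be the pullback of $\sigma_{w+1}$ under $\otimes\oO(1)$. By the Koszul complex, its central charge is a perturbation of $Z_w$. Take $w=i/100$. The amplitude from $\sigma^+_w$ to $\sigma^+_{-1/2}$ is in $[-0.01,1/2]$. The slices of $\sigma^+_{-1/2}$ are generated by the objects $\pi^*F(-1)$ and $\pi^*(F\otimes\det\nN^\vee)(-2)[1]$. By the Koszul complex again, these functors have amplitude in $[-1/2,1/2]+o(1)$ for $\sigma_w$. So the amplitude from $\sigma_w^+$ to $\sigma_w$ is in $[-0.51,1]+o(1)$. By Lemma \ref{lem:rigid} with $a=1/4$, $\sigma_w^+$ is a perturbation of $\sigma_w$. By uniqueness of lifts this holds on all compact subsets of $\bbH$.

By Lemma \ref{lem:two}(1), $Z_\bullet(E)$ has no zero in $\bbH$ if $E$ is $\sigma_w$-semistable. So phases increase with $\Ree w$ at speed at most $1/(\pi\Imm w)$. This proves (1), and (2) follows.
\end{proof}

\begin{lem}\label{lem:product}
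For $\sigma\in\Stab(X)$ and $w\in\bbH$ there is a stability condition $\sigma\boxtimes w$ on $X\times\bbP^N$, continuous in $w$, with central charge $Z(p_{X*}(e^{(1-w)h}\ch E))$, where $h=c_1(\oO(1))$. It has the following properties.
\begin{enumerate}
\item Tensoring by $\oO(1)$ has amplitude in $[0,N/(\pi\Imm w)]$.
\item $F\mapsto F\boxtimes\oO(k)$ has amplitude $\frac N\pi\arg(k+1-w)$.
\item If a Fourier--Mukai functor $\Phi$ has amplitude in a closed interval $I$, so does $\Phi\boxtimes\mathrm{id}$.
\end{enumerate}
In particular $\sigma_\nu\boxtimes w_\nu$ is large if $\sigma_\nu$ is large and $\Imm w_\nu\to\infty$.
\end{lem}
\begin{proof}
For $N=1$ only (3) is new. Let $u(w)$ be the supremum of $\phi(E)-\phi(F)$ over pairs of semistable objects with $\Hom((\Phi\boxtimes\mathrm{id})E,F)\ne0$. The proof of Lemma \ref{lem:max}, applied to pairs, shows that $u$ is subharmonic. Comparison with $\sigma_{1/2}$ shows that it is bounded above. Its boundary values are at most $-\inf I$ on $(0,1)$, and hence on $\bbR\setminus\mathbb Z$ by periodicity. Therefore $u\le-\inf I$. The upper bound is similar.

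Iterating gives a continuous family on $X\times(\bbP^1)^N$ over $(\bbH\cup(0,1))^N$. At a real point, an object is semistable exactly when its $2^N$ projections are semistable of one phase. So the family does not depend on the order of the factors, and on the diagonal it is $S_N$-invariant.

Let $p$ be the quotient map to $X\times\bbP^N$. By \cite[Corollary 4.2]{Li}, $p^*p_*E$ is an extension of permutations of $E$, twisted by line bundles of nonpositive multidegree. So $p^*p_*$ has amplitude $\le0$. By \cite[Proposition 3.4]{Li}, there is then a stability condition on $X\times\bbP^N$ for which $p^*$ has amplitude $0$. We divide its central charge by $N!$.
\end{proof}

\begin{prop}\label{prop:unique}
Two large sequences with the same central charges agree for $\nu\gg0$.
\end{prop}
\begin{proof}
Embed $X\subset\bbP^N$. For $a\gg0$ let $\rho^a$ be the restriction to $X$ of the stability condition on $\pt\times\bbP^N$ with $w=ia$. For $\nu\ge\nu_0$ and $a\ge a_0$, we can also restrict $\sigma_\nu\boxtimes ia$ to the graph of the embedding. Call the result $\sigma_\nu^a$.

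Fix $a=a_0$. For large $k$, the functors $F\mapsto F\boxtimes\oO(k)$ and $F\mapsto F\boxtimes\oO(-k)[N]$ have amplitude in $[-1/8,1/8]$. On the graph, the right adjoint of the first and the left adjoint of the second are twists by line bundles. So for $\nu\gg0$ the amplitude from $\sigma_\nu^{a_0}$ to $\sigma_\nu$ is in $[-1/4,1/4]$.

Now fix $\nu\gg0$. By Lemma \ref{lem:product}(3), the functor $G\mapsto L_+\boxtimes G$ has amplitude $\ge-1/8$, and $G\mapsto L_-[n]\boxtimes G$ has amplitude $\le1/8$. In the same way, for $a\gg0$ the amplitude from $\sigma_\nu^a$ to $\rho^a$ is in $[-1/4,1/4]$.

Apply this to both sequences. By Lemma \ref{lem:rigid}, the two paths $\sigma^a_\nu$ agree for $a\gg0$, and hence at $a=a_0$. Now apply Lemma \ref{lem:rigid} once more.
\end{proof}

\subsection{Lifting the quantum central charge}
\begin{prop}\label{prop:canonical}
On some large radius neighborhood $U$, the charge $Z_{\tau,1}$ has a $C$-bounded lift $\sigma(\tau,1)$, compatible with twists by line bundles, with the following property. Let $H_1,\dots,H_r$ be globally generated line bundles spanning $N^1(X)$, with $H_1$ very ample. If $\tau^{(0)}\to0$ and $\Ree\tau^{(1)}=-\sum a_iH_i$ with all $a_i\to\infty$, then $\sigma(\tau,1)$ is large.
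\end{prop}
\begin{proof}
Embed $X$ in a product of projective spaces by the $H_i$. Apply Lemma \ref{lem:product} repeatedly, starting from a point, and restrict to $X$. The central charge is $\int e^{-\sum w_iH_i}\gamma\ch$ for a fixed $\gamma$, and the family is large as all $\Imm w_i\to\infty$. Put $\tau^{(1)}=2\pi i\sum w_iH_i$. By Lemma \ref{lem:large}(2), $Z_{\tau,1}$ is a perturbation of this charge, and $s_E/Z(E)\to\pt$ uniformly on semistable objects.

We get a lift on the tube over a translate of the cone spanned by the $-H_i$. It is $C$-bounded with $C=2\|\pt\|$. By Proposition \ref{prop:unique}, deep in the cone it is independent of all choices and compatible with twists. Exhaust $\Amp(X)$ by an increasing sequence of such cones, and apply Proposition \ref{prop:tube}(2) for each $\tau^{(\ge2)}$.
\end{proof}

\begin{defi}\label{def:A}
Suppose that $r\cdot\tau\in U$ for some $r>0$. For $|t|=r$ put $\sigma(\tau,t)=\sigma(t\cdot\tau,1)$. Continue this lift of $Z_{\tau,t}$ along each ray, in the direction of increasing $|t|$, for as long as possible. We say that $X$ \emph{satisfies} (A) if, after shrinking $U$, the lift $\sigma(\tau,t)$ is defined and $C$-bounded for all $\tau\in U$ and $|t|\ge1$.
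\end{defi}

The set of possible $r$ is an interval, so $\sigma(\tau,t)$ is well defined. It is continuous on its domain, which is open. By \eqref{eq:hom}, rescaling $\tau$ by a fixed $r$ changes only the constants.

\begin{lem}\label{lem:oneray}
Fix $\tau_0\in N^1(X)_\bbR$ and $r>0$ with $r\cdot\tau_0\in U$. Suppose that $\sigma(\tau,t)$ is defined and $C$-bounded whenever $\Ree\tau^{(1)}=\tau_0$, $\tau^{(\ge2)}$ is small and $|t|\ge r$. Then $X$ satisfies (A).
\end{lem}
\begin{proof}
We may assume $r=1$. Fix $\tau^{(\ge2)}$ and use the variables $(\tau^{(1)},\log t)$. By periodicity, we have a bounded lift on the tube over a neighborhood of the half-line $\{\tau_0\}\times\bbR_{\ge0}$. By Proposition \ref{prop:canonical}, we also have one over $(\tau_0-\Amp(X))\times(-\delta,\delta)$. The union is connected, and its convex hull contains $(\tau_0-\Amp(X))\times\bbR_{\ge0}$. Apply Proposition \ref{prop:tube}(2).
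\end{proof}

\section{Gluing regions of stability conditions of blowups}\label{sec:gluing}

Let $\iota\colon S\to Y$ be a smooth subvariety of codimension two, with normal bundle $\nN$ and ideal $I$. Let $f\colon X\to Y$ be the blowup, with exceptional divisor $j\colon D\to X$ and projection $\pi\colon D\to S$. Put $\oO(1)=\oO(-D)$ and
\[
\sA F=j_*\pi^*(F\otimes\det\nN^\vee)(-1)[2],\qquad\sB F=j_*\pi^*F .
\]
Orlov's decompositions \cite{Orl} are $\langle\sA\dD^b(S),f^*\dD^b(Y)\rangle$ and $\langle f^*\dD^b(Y),\sB\dD^b(S)\rangle$. They are related by the triangle $f^*\iota_*F\to\sB F\to\sA F$. With $E_k=f_*(E(-k))$, every $E$ fits into triangles
\begin{equation}\label{eq:triangles}
f^*E_0\to E\to\sA E_S,\qquad\sB E_S\to E\to f^*E_1,\qquad\iota_*E_S\to E_0\to E_1 .
\end{equation}
Take a large sequence on $Y$, restrict it to $S$, and define $Z_w$ by \eqref{eq:Zw}. Then
\[
Z_w(E)=Z(E_0)-wZ(E_S)=Z(E_1)+(1-w)Z(E_S).
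\]
Let $\Omega_a$ be the following region in the universal cover of $\bbC^*$. We require $\arg w\le\pi/2$. Where $|\arg w|\le\pi/2$, we also require $\Ree w\le1/2$ and $\Imm w\le a$.

\begin{prop}\label{prop:gluing}
\begin{enumerate}
\item For each $a$ and $\nu\gg0$, $Z_w$ lifts to a family $\sigma_w$ on $\Omega_a$. For $\arg w\le-\pi$ it is glued along the first decomposition.
\item On $\Omega_a$, semistable objects satisfy $m(E_0)+|w|m(E_S)\le C_a|Z_w(E)|$.
\item $\sigma_w$ is large as $\Imm w\to\infty$ slowly.
\end{enumerate}
The same holds on the reflection of $\Omega_a$ under $w\mapsto1-\bar w$, with the second decomposition and with $E_1,1-w$ in place of $E_0,w$.
\end{prop}
\begin{proof}
\emph{Step 1: the lower half-plane.} We have
\[
\Hom(\sA F,f^*W[1])=\Hom(\iota_*F,W),\qquad\Hom(f^*W,\sB F)=\Hom(W,\iota_*F).
\]
Put $\alpha=\frac1\pi\arg(-w)$ and $\alpha'=\frac1\pi\arg(1-w)$, with $0<\alpha'<\alpha<1$ on the lower half-plane. Lemma \ref{lem:glue} applies to the first decomposition for $\alpha\le0$, and to the second for $\alpha'\ge1$. By Lemma \ref{lem:two}, both families extend over the lower half-plane. For the first, $f^*$ and $\sA$ have amplitudes $0$ and $\alpha$. For the second, $f^*$ and $\sB$ have amplitudes $0$ and $\alpha'$, so $\sA$ has amplitude in $[\alpha',1]$.

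The amplitude from the first family to its member at $w=-1$ is in $[-\alpha,0]$. From there to the second family it is in $[0,1]$. By Lemma \ref{lem:rigid} the two families agree.

\emph{Step 2: the projections.} By adjunction, $E\mapsto E_S$ has amplitude in $[-\alpha,-\alpha']$. Likewise $E_0$ has amplitude $\le0$ and $E_1$ has amplitude $\ge0$. The right adjoint of $E_0$ is $f^!W=f^*W(-1)$. By \eqref{eq:triangles} it is an extension of $\sB\iota^!W$ and $f^*(W\otimes I^\vee)$. The left adjoint of $E_1$ is $f^*W(1)$, an extension of $f^*(W\otimes I)$ and $\sA\iota^*W[-1]$. Lemma \ref{lem:large}(1) now bounds the amplitudes, uniformly in $w$:
\begin{equation}\label{eq:amp}
E_0:\ [-\alpha'-o(1),0],\qquad E_1:\ [0,1-\alpha+o(1)].
\end{equation}
Suppose that $\alpha\le3/4$. Then the HN factors contributing to $Z(E_0)$ and $-wZ(E_S)$ have charges in a sector of angle at most $3\pi/4+o(1)$. This gives (2). If $\alpha\ge3/4$ and $w\in\Omega_a$, then $\alpha'\le1/4$. The same reasoning applies to $(1-w)Z(E_0)$ and $wZ(E_1)$, and (2) follows from $m(E_S)\le m(E_0)+m(E_1)$. The reflected region is symmetric.

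\emph{Step 3: the upper half-plane.} By (2) the family extends across each $w_0\in(0,1)$. There $E_0$ and $E_1$ have amplitude $o(1)$ by \eqref{eq:amp}. So Lemma \ref{lem:two} applies to the two terms of \eqref{eq:Zw}, with $\vartheta=o(1)$. Given $w\in\bbH$, choose $w_0$ with $w_0/(1-w_0)=|w/(1-w)|$. We obtain $\sigma_w$, and the amplitude from $\sigma_{w_0}$ to $\sigma_w$ is in
\begin{equation}\label{eq:sandwich}
[\alpha_-,\alpha_+],\qquad\alpha_-=\tfrac1\pi\arg(1-w),\quad\alpha_+=\tfrac1\pi\arg w .
\end{equation}
On our region $\alpha_+-\alpha_-$ is bounded away from $1$. Hence $m(E_k)\le C_a|Z(E_k)|$ for $k=0,1$, and Lemma \ref{lem:two}(2) gives (2).

\emph{Step 4: comparison with a large family.} Embed $X\subset Y\times\bbP^N$ so that the hyperplane bundle is a twist of $\oO(1)$ by a line bundle from $Y$. Fix $w$ with $0\le\Ree w\le1$ and $\Imm w$ large. Let $\sigma'$ be the restriction of $\sigma_\nu\boxtimes(w+w_1)$. For a suitable real constant $w_1$, its central charge is $Z(\gamma E_0)-wZ(\gamma'E_S)$, where $\gamma$ and $\gamma'$ have constant term $1$. By (2) and Lemma \ref{lem:large}(2), this is a perturbation of $Z_w$. It suffices to show that $\sigma'$ is the corresponding perturbation of $\sigma_w$.

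By Proposition \ref{prop:unique}, the restriction of $\sigma'$ to $D$ is a perturbation of the stability condition in Lemma \ref{lem:P1}, for $\nu\gg0$. (Twisting $\nN$ by a line bundle only causes a perturbation.) So $F\mapsto j_*\pi^*F(k)$ has amplitude $\frac1\pi\arg(k+1-w)+o(1)$ for $\sigma'$. By Lemma \ref{lem:product}(2), for a fixed large $k$ the functor $f^*(-)(k)$ has amplitude $\ge\alpha_-$, and $f^!(-)(-k)$ has amplitude $\le\alpha_+$. Now use the triangles
\[
f^*W(k+1)\to f^*W(k)\to j_*\pi^*\iota^*W(k),
\]
in which $\iota^*$ has amplitude in $[0,2+o(1)]$. By induction, $f^*$ and $f^*(-)(1)$ have amplitude $\ge\alpha_--o(1)$. Similarly $f^!$ and $f^!(-)(1)$ have amplitude $\le\alpha_++o(1)$. By adjunction, $E_0$ and $E_1$ have amplitude in $[-\alpha_+,-\alpha_-]+o(1)$ for $\sigma'$.

For $\sigma_{w_0}$, the functor $E\mapsto E_0\oplus E_1$ has amplitude $o(1)$ and kills no nonzero object. So it computes $\phi^\pm(E)$ up to $o(1)$. By \eqref{eq:sandwich}, the amplitude from $\sigma'$ to $\sigma_w$ is at most $\alpha_+-\alpha_-+o(1)<1$ in absolute value. Lemma \ref{lem:rigid} finishes the proof.
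\end{proof}

\section{Quantum differential equations for blowups}\label{sec:qde}

We treat two cases together. Either $f\colon X\to Y$ is the blowup of Section \ref{sec:gluing}, or $X=Y\times\bbP^1$. In the product case we put $S=Y$ and $\sA F=F\boxtimes\oO(-1)[1]$. Let $\xi=c_1(\oO(1))$, and let $H$ be very ample on $Y$. Consider the parameters
\begin{equation}\label{eq:param}
\tau=f^*(-bH+\upsilon)+\xi\log q+\eta,\qquad\upsilon\in iN^1(Y)_\bbR,\quad|q|=1 .
\end{equation}
By homogeneity, $\star_\tau$ is holomorphic in $(Q,\eta)$ near $0$, where $Q=e^{-b}$. We can write $s_E=G\,s_E^\circ$. Here $s_E^\circ$ is defined with $\eta=0$, using only the curves contracted by $f$. The matrix $G$ is holomorphic in $(Q,\eta)$ and entire of exponential type in $t$. It is the identity if $(Q,\eta)=0$ or $t=0$. Put
\[
x=e^{\pi i}qt\ \text{ (blowup)},\qquad x=2e^{\pi i}q^{1/2}t\ \text{ (product)}.
\]

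\subsection{The extremal equation}
We first compute $s^\circ$. By \eqref{eq:hom} we may take $t=1$ and let $q$ vary. We omit the factor $e^{bH-\upsilon}$.

For the blowup, only the class of a fiber of $\pi$ contributes to $\xi\star$, for dimension reasons. So $\xi\star=\xi\cup+\,q\,j_*\pi^*\pi_*j^*$. Let $\delta_1,\delta_2$ be the Chern roots of $\nN$, and let $\theta=q\partial_q$. For $s=f^*a+j_*\pi^*a'$, equation \eqref{eq:qde} reads
\[
\theta a=-\iota_*a',\qquad\theta a'=\iota^*a+(\delta_1+\delta_2+q)a' .
\]
Suppose that $(\theta-\delta_1)(\theta-\delta_2)g=q\theta g$. Then $(\iota_*(g\beta),-\theta g\cdot\beta)$ is a solution for every class $\beta$ on $S$. If $g=1+\delta_1\delta_2h$, then so is $(\alpha+\iota_*(h\iota^*\alpha),-\theta h\cdot\iota^*\alpha)$ for every class $\alpha$ on $Y$. In terms of Kummer's function $\mathrm U$ \cite[Chapter 13]{DLMF}, two solutions are
\begin{align*}
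g_Y&=q^{\delta_1}\mathrm U(\delta_1,1+\delta_1-\delta_2,q)=1+O(q^{-1})&&(|\arg q|<3\pi/2),\\
g_S&=e^{-x}x^{\delta_1}\mathrm U(1-\delta_2,1+\delta_1-\delta_2,x)\sim e^{-x}x^{\delta_1+\delta_2-1}&&(|\arg x|<3\pi/2).
\end{align*}

\begin{lem}\label{lem:kummer}
The section $s^\circ_{f^*W}$ is given by $g_Y$ and $\alpha=\hG_Y\Ch W$. The section $s^\circ_{\sA F}$ is given by $e^{-2\pi ic_1(\nN)}g_S(x)$ and $\beta=(2\pi i)^{-1}\hG_S\Ch F$. The section $s^\circ_{\sB F}$ is given by $g_S(e^{-2\pi i}x)$ and the same $\beta$.
\end{lem}
\begin{proof}
It suffices to compare the leading terms $q^{-\xi}\hG_X\Ch(E)$ as $q\to0$. By deformation to the normal cone, $f_*(q^{-\xi}\hG_X)=\hG_Y(1+\iota_*h_0)$ for a universal series $h_0$. Localization on the blowup of $\nN$ gives
\[
1+\delta_1\delta_2h_0=q^{\delta_1}\frac{\Gamma(\delta_2-\delta_1)}{\Gamma(\delta_2)}+q^{\delta_2}\frac{\Gamma(\delta_1-\delta_2)}{\Gamma(\delta_1)} .
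\]
This is the leading term of $g_Y$. For $E=j_*\pi^*F(k)$, Riemann--Roch and the reflection formula give the leading term
\[
\sum_i\operatorname*{Res}_{\lambda=-\delta_i}\frac{\Gamma(\lambda+\delta_1)\Gamma(\lambda+\delta_2)}{\Gamma(1+\lambda)}\,(e^{-\pi i(2k+1)}q)^{-\lambda}
\]
for the coefficient of $\beta$. This is the leading term of $g_S(e^{-\pi i(2k+1)}q)$.
\end{proof}

Setting $\delta_i=0$ gives Karube's path. For a point $p\in S$, the charge of $\sA\oO_p$ is $-w(x)$, where
\[
w(x)=\frac i{2\pi}\int_x^\infty\frac{e^{-u}}u\,du .
\]
In the product case, $s^\circ$ is the tensor product of the classical section of $Y$ and the section of $\bbP^1$. On $\bbP^1$ we have $Z(\oO(k))=-\frac i\pi K_0(e^{-\pi i(k+1)}x)$, as in \cite{HL}. So the parameter of Lemma \ref{lem:P1} is given by $e^{\lambda(x)}=-K_0(x)/K_0(e^{-\pi i}x)$.

\begin{lem}\label{lem:path}
Let $0\le\arg x\le\pi$ and $|x|\ge x_1>0$. Then $w(x)$ lies in some fixed $\Omega_a$, and $\arg w(x)\le\pi/2-\Imm x$. Also $\Imm\lambda(x)\le\pi-\delta$ for some $\delta>0$, and $\Imm\lambda(x)=-2\Imm x+O(1)$. In both cases, the corresponding $w$ has $\Imm w\to+\infty$ as $x\to0$.
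\end{lem}
\begin{proof}
We have $-2\pi ie^xw=\int_0^\infty e^{-u}(x+u)^{-1}du$. This is nonzero, has argument in $[-\arg x,0]$, and is asymptotic to $1/x$. This bounds $\arg w$, and bounds $\Imm w$ where $\arg w\ge0$. The region where $|\arg w|<\pi/2$ lies in the strip $\Imm x\le\pi$. On its boundary $\Ree w$ is $0$ or $1/2$, and $\Ree w$ is bounded near $x=0$. So $\Ree w\le1/2$ there, by the Phragm\'en--Lindel\"of principle.

The function $K_0$ has no zeros for $|\arg x|\le\pi$ \cite[\S10.42]{DLMF}, so $\Imm\lambda$ is harmonic. For $x>0$ we have $K_0(e^{\pm\pi i}x)=K_0(x)\mp\pi iI_0(x)$. Hence $\Imm\lambda<\pi$ on the two boundary rays. Moreover $\Imm\lambda\to\pi$ at $0$, and $\Imm\lambda=\pi/2-2\Imm x+o(1)$ at infinity. Apply the maximum principle. The last claim follows from the logarithmic singularities at $x=0$.
\end{proof}

\subsection{The analytic decomposition}
We recall \cite[Theorem 5.18]{Iri23} and \cite[Theorem 5.1]{IK}; see also \cite{Iri26}. There is an invertible formal change of variables $\eta\mapsto(\eta_Y,\eta_S)$, depending on $Q$ and vanishing at $(Q,\eta)=0$. There is also an isomorphism $\Psi$, formal in $Q$, $\eta$ and $1/t$. It maps the quantum connection of $X$ to the sum of those of $Y$ and $S$ at
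\[
\tau_Y=-bH+\upsilon+\tau_Y^\circ(q)+\eta_Y,\qquad\tau_S=(-bH+\upsilon)|_S+\tau_S^\circ(q)+\eta_S .
\]
All of these are homogeneous. Let $\Psi^\circ$ be the value of $\Psi$ at $(Q,\eta)=0$. As $q\to\infty$ we have the following, with nonzero constants $\kappa,\kappa_\pm$.
\begin{itemize}
\item For the blowup, $\tau_Y^\circ=q^{-1}[S]+\cdots$ is a polynomial in $q^{-1}$ with coefficients in $N^{\ge2}(Y)$. Moreover $\tau_S^\circ=-q+(\pi i-\log q)c_1(\nN)+O(q^{-1})$, and $\Psi^\circ(f^*\alpha+j_*\pi^*\beta)=(\alpha,\kappa\beta)+O(q^{-1})$.
\item For the product, $\tau_Y^\circ$ and $\tau_S^\circ$ are $\pm2q^{1/2}+O(q^{-1/2})$. For $k=0,1$, the components of $\Psi^\circ(\alpha\xi^k)$ are $\kappa_\pm q^{-1/4}(\pm q^{1/2})^k(\alpha+O(q^{-1/2}))$.
\end{itemize}
Put $e_Y=(\dim X-\dim Y)/2$ and $e_S=(\dim X-\dim S)/2$.

\begin{prop}\label{prop:RH}
The change of variables preserves algebraic classes and converges on them. For small $(Q,\eta)$, $|t|\ge1$ and $0\le\arg x\le\pi$, we have
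\[
s_{f^*W\oplus\sA F}(\tau,t)=\Phi\bigl(t^{-e_Y}s_W(\tau_Y,t),\,t^{-e_S}s_F(\tau_S,t)\bigr),
\]
where $\Phi^{\pm1}$ are uniformly bounded. As $(Q,\eta)\to0$ and $t\to\infty$, $\Phi$ has a limit $\Phi_\infty$. The quantum algebra at $(Q,\eta)=0$ has two local factors. Their socles are spanned by $\Phi_\infty(\pt_Y)$ and $\Phi_\infty(\pt_S)$, and $\int_X$ is nonzero on both. For the blowup, the same holds for $\pi\le\arg x\le2\pi$ with $\sB$ in place of $\sA$.
\end{prop}
\begin{proof}
At $(Q,\eta)=0$, the displayed formula defines matrices $\Phi_0^\circ$ and $\Phi_1^\circ$ on the two half-planes. (For the product, use $F\boxtimes\oO(1)$ on the second.) Apply $\Psi^\circ$ to the asymptotic expansions of the sections computed above. The results are formal flat sections in $q$, so their components are $e^{-\tau_Y^\circ}$ and $e^{-\tau_S^\circ}$ times constant classes. Comparing leading terms shows that these classes are $\hG_Y\Ch W$ and $\hG_S\Ch F$, up to nonzero scalars which we absorb into $\Psi$. Thus both $\Phi_k^\circ$ have asymptotic expansion $(\Psi^\circ)^{-1}$. The claims on $\Phi_\infty$ follow from the leading term of $\Psi^\circ$ and from the asymptotics of $w(x)$ and $K_0(x)$.

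On the two rays where $x$ is real, $(\Phi_0^\circ)^{-1}\Phi_1^\circ-1$ is flat with zero asymptotic expansion. So it is $O(e^{-c|t|})$.

Put $p=(Q,\eta_Y,\eta_S)$, and let $G'$ be the analogue of $G$ for the sum of the connections of $Y$ and $S$. Flatness gives
\[
\Psi^{-1}=G\,(\Psi^\circ)^{-1}G'^{-1}.
\]
This is a Birkhoff factorization, which determines $G$ and $\Psi$ order by order in $p$. It also determines $\eta$, since $G^{-1}1=1+t\eta+O(t^2)$. So algebraic classes are preserved. It also shows that the Taylor coefficients in $p$ of $\Phi_k=G\Phi_k^\circ G'^{-1}$ are bounded as $t\to\infty$.

Define $R=G$ for $|t|<1$, and $R=\Phi_k(\Phi_k^\circ)^{-1}$ for $|t|>1$ in the $k$-th half-plane. As a formal series in $p$, this is a bounded solution, with $R(0)=1$, of a Riemann--Hilbert problem. The jumps are
\[
J_k=\Phi_k^\circ G'^{-1}(\Phi_k^\circ)^{-1}
\]
on the two half-circles, and $J_0^{-1}J_1$ on the two rays.

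At $p=0$ the Euler operators of $Y$ and $S$ each have one eigenvalue. So \eqref{eq:qde} and the Schwarz lemma give $\|G'^{\pm1}-1\|\le C|p|e^{c|t|/4}$ for small $p$. Hence the jumps are $1+O(|p|e^{-c|t|/2})$. They are holomorphic near the contour, and compatible where its pieces meet. The small norm theorem \cite[Chapter 8]{FIKN} gives a solution $1+O(|p|)$ which is holomorphic in $p$. By Liouville's theorem, applied order by order, its Taylor series is $R$. Thus $G$ and $\eta$ converge as series in $p$, and $\Phi_k=(1+O(|p|))\Phi_k^\circ$.
\end{proof}

\section{Semiorthogonal decompositions from quantum central charges}\label{sec:sod}

In this section $X$ satisfies (A) on $U$. For a semistable object put $v(E)=s_E/Z(E)$. These vectors are uniformly bounded.

\subsection{Semistable objects for large $t$}
\begin{lem}\label{lem:weak}
Let $\tau_k\in U$ stay away from $\partial U$, and suppose that $\star_{\tau_k}$ converges to a product $\star$. Let $t_k\to\infty$, and let $E_k$ be $\sigma(\tau_k,t_k)$-semistable. Then each limit point of $v(E_k)$ is a convex combination of common eigenvectors $e$ of the operators $\alpha\star$, with $\int e=1$ and $\|e\|\le C$.
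\end{lem}
\begin{proof}
Let $K$ be the closed convex hull of all such limit points, where we also allow changes of $\tau_k$ by $o(1)$. Fix a vector $v_0$ and put $g(v)=\|v-v_0\|^2$. It suffices to show that $\max_Kg$ is attained at a common eigenvector, since a compact convex set is the intersection of the balls containing it.

Suppose not. Put $V_\alpha(v)=\alpha\star v-(\int\alpha\star v)v$, with $\alpha$ in an orthonormal basis. Then $\sum\|V_\alpha\|^2\ge c$ near the points of $K$ where $g$ is maximal. Choose a sequence with $g(v(E_k))\to\max_Kg$. On the ball $\|\tau-\tau_k\|\le1/|t_k|$, maximize $u_\eps-\delta|t_k|^2\|\tau-\tau_k\|^2$, with $u_\eps$ as in Lemma \ref{lem:max}. For $k$ large and $\eps$ small, the maximum is interior. It is attained by a stable $E$ with $g(v(E))\ge\max_Kg-o(1)$. By \eqref{eq:qde}, the Laplacian of $g(v(E))$ is at least $3c|t_k|^2$ there. For small $\delta$ this contradicts maximality.
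\end{proof}

Let $U^\circ\subset U$ be the connected dense open set where $-\sE\star$ has the largest number of distinct eigenvalues $u_i$. Fix $\tau\in U^\circ$ and a ray $\arg t=\vartheta$, and put $\rho_i=\Ree(u_ie^{i\vartheta})$. On a narrow sector around the ray, \eqref{eq:qde} can be block diagonalized \cite[\S12]{Was}. This gives a splitting $\Lambda_\bbC=\bigoplus V_i$, and we write $s=\sum s_i$. The subspace of values of the $s_i$ converges to the generalized eigenspace of $u_i$. For $\gamma\in V_i$ we have $\|s_\gamma(t)\|=e^{\Ree(u_it)+o(|t|)}\|\gamma\|$.

Put $Z_i=\int s_i$, $v_i=s_i/Z$ and $y_i=Z_i/Z$. By Lemma \ref{lem:weak}, uniformly on semistable objects,
\begin{equation}\label{eq:speed}
\partial_t\log Z(E)=\sum y_iu_i+o(1),\qquad\operatorname{dist}(y_i,[0,1])=o(1).
\end{equation}
The \emph{rate} of an object is $\limsup|t|^{-1}\log m_t(E)$ along the ray. By (A) and \eqref{eq:qde}, it is locally Lipschitz in $(\tau,\vartheta)$, uniformly in $E$. The objects of rate at most $\rho$ form a thick subcategory $\dD_{\le\rho}$. Their classes lie in the Stokes filtration $F_{\le\rho}=\bigoplus_{\rho_i\le\rho}V_i$.

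\begin{defi}\label{def:B}
We call $(\tau,\vartheta)$ \emph{generic} if $\tau\in U^\circ$ and the $\rho_i$ are distinct. Condition (B) holds at such a point if each $\dD_{\le\rho_i}$ is admissible and its classes span $F_{\le\rho_i}$.
\end{defi}

\begin{lem}\label{lem:threshold}
Suppose that $F_{\le\rho}$ is defined over $\bbQ$, that $\rho<\rho'$, and that no $\rho_i$ lies in $(\rho,\rho']$. Then there is $T$ with the following property. If $m_t(E)\le e^{\rho'|t|}$ at one point of the ray with $|t|\ge T$, then $E\in\dD_{\le\rho}$.
\end{lem}
\begin{proof}
Lattice vectors outside $F_{\le\rho}$ stay at a positive distance from it. So by (A), for $|t|\ge T$ a semistable object with such a class has mass greater than $2e^{\rho'|t|}$. Thus all HN factors of $E$ have classes in $F_{\le\rho}$. By \eqref{eq:speed}, $\log m_t(E)$ then grows with speed at most $\rho+o(1)$, and the hypothesis persists.
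\end{proof}

\begin{lem}\label{lem:strong}
There are $A,c>0$ such that, for large $t$ in a smaller sector, all semistable objects satisfy
\[
|\Imm y_i|\le e^{-c|t|},\qquad\|v_i\|\le A\Ree y_i+e^{-c|t|}.
\]
\end{lem}
\begin{proof}
On a generalized eigenspace with nilpotent part $\mathsf n$, replace the norm by $\sum_k\epsilon^{-k}\|\mathsf n^kv\|$. Then for large $t$,
\begin{equation}\label{eq:block}
\|s_i'-u_is_i\|\le2\epsilon\|s_i\| .
\end{equation}
The norm is unchanged on eigenvectors. So by Lemma \ref{lem:weak} there is $A$, independent of $\epsilon$, such that $\|v_i\|\le A$ for large $t$ and $|\int v|\le A\|v\|$. Fix $\epsilon$ small compared with $A^{-2}\min|u_i-u_k|$. Consider the convex function
\[
g=\sum_i(\Imm y_i)^2+\sum_i\max(0,\|v_i\|-A\Ree y_i)^2 .
\]
Fix a stable object and a point $t$. For all $i$ except at most one index $i_0$, the number $u_i-Z'/Z$ is bounded away from $0$. Since $\sum y_i=1$, we have $g\le C\sum_{i\ne i_0}\|v_i\|^2$.

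Let $i\ne i_0$. If $|y_i|\ge\|v_i\|/2A$, then $|y_i'|\ge c\|v_i\|$ by \eqref{eq:block}. Otherwise choose a linear form $l$ of norm one with $l(v_i)=\|v_i\|$ at $t$. Then $h=l(v_i)-Ay_i$ satisfies $\Ree h\ge\|v_i\|/2$ and $|h'|\ge c\|v_i\|$. Recall that $\Delta(\Ree h)^2=2|h'|^2$ for holomorphic $h$. Hence $g$ is touched from below at $t$ by a smooth function with Laplacian at least $c_0^2g$, for a fixed $c_0>0$.

Now work on a disc of radius $c|t_0|$ around $t_0$. Let
\[
\psi=Ce^{-c'|t_0|}\bigl(\cosh c_0\Ree(t-t_0)+\cosh c_0\Imm(t-t_0)\bigr),
\]
with constants such that $\psi\ge g$ on the boundary. Note that $\Delta\psi=c_0^2\psi$. By Lemma \ref{lem:max}, at a maximum of $u_\eps-\psi$ the maximizing object satisfies $g\le\psi$. Letting $\eps\to0$ gives $g\le\psi$ at $t_0$ for all semistable objects.
\end{proof}

\subsection{Mutations}
\begin{thm}\label{thm:mutation}
Suppose that $X$ satisfies (A), and that (B) holds at one generic point. Then (B) holds at all generic points, and the resulting decompositions are mutation-equivalent.
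\end{thm}
\begin{proof}
On a connected set of generic points the Stokes filtration is constant, since the growth rates of flat sections are continuous. If it is defined over $\bbQ$, Lemma \ref{lem:threshold} shows that the rate of every nonzero object is one of the $\rho_i$. By continuity, the $\dD_{\le\rho_i}$ are then constant too.

Let $e_k$ be the idempotent of the $k$-th generalized eigenspace. Flatness of \eqref{eq:qde} gives $du_i(e_k)=-\delta_{ik}$. So a general path meets only one equality $\rho_i=\rho_k$ at a time. We may cross such a wall by varying $\vartheta$ through a value $\vartheta_0$, with $\tau$ fixed. Normalize so that $\rho_1=\rho_2=0$ at $\vartheta_0$.

Let $F_-$ be the sum of the $V_i$ with $\rho_i<0$. Put $F^{i}=F_-\oplus V_i$ for $i=1,2$, and $F_0=F^1+F^2$. Assume that (B) holds on the side where $\rho_2<\rho_1$. Let $\dD_-\subset\cC_2\subset\dD_0$ be the subcategories corresponding to $F_-\subset F^2\subset F_0$. By continuity, $\dD_-$ and $\dD_0$ are steps of the filtration by rates for all $\vartheta$ near $\vartheta_0$.

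Choose finitely many objects of $\dD_0$ which generate it as a thick subcategory and whose classes span $F_0$. We call their HN factors on the ray $\vartheta_0$ simply \emph{factors}. For any $\eps>0$ and large $|t|$, the factors have mass at most $e^{\eps|t|}$. Their classes lie in $F_0$, and have size at most $e^{2\eps|t|}$ in $F_0/F_-$.

\emph{Step 1. For $T\gg0$ there is $|t|\in[T,T+1]$ at which every factor has class in $F^1$ or in $F^2$.} Put $\kappa=c/10$, with $c$ as in Lemma \ref{lem:strong}. Call a factor \emph{mixed} if $\|s_1\|,\|s_2\|\ge e^{-\kappa|t|}$. For a mixed factor, Lemma \ref{lem:strong} gives $\|s_i\|\le2A|Z_i|$ for $i=1,2$, and $|\arg(Z_1/Z_2)|\le e^{-c|t|/2}$. By \eqref{eq:block}, on an interval of fixed length around such a time, $\arg(Z_1/Z_2)$ moves with speed bounded below. So each class in $F_0/F_-$ is that of a mixed factor only on a subset of $[T,T+1]$ of measure $O(e^{-cT/2})$. There are $e^{O(\eps T)}$ classes. Hence at some time no factor is mixed.

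At this time the class of each factor is within $e^{-\kappa T/2}$ of $V_1$ or of $V_2$, modulo $F_-$. Let $W_T$ be the span of the classes of the first kind. Take any $\dim V_1+1$ such classes, from $T$ or from $T+1$. Their exterior product is an integral vector of norm $o(1)$, so it vanishes. The same holds for the second kind, and the two kinds together span $F_0/F_-$. So $W_T$ has dimension $\dim V_1$ and is independent of $T$. It has integral bases of size $e^{O(\eps T)}$ within $e^{-\kappa T/2}$ of $V_1$, so it equals $V_1$. The same applies to $V_2$. This proves the claim, and shows that $F^1$ is defined over $\bbQ$. Let $\cC_1$ be the corresponding step of the filtration on the side where $\rho_1<\rho_2$.

\emph{Step 2. There is $\delta>0$ with the following property. Suppose that $t$ is large, that $|\arg t-\vartheta_0|\le\delta$, that $m_t(E)\le e^{\delta|t|}$, and that all HN factors of $E$ have classes in $F^i$. Then the last condition persists along any segment or arc of length at most $\delta|t|$.} For the HN factors $E^l$, put
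\[
m'=\sum_l\sum_{V_k\not\subset F^i}|Z(E^l)|\Ree y_k(E^l).
\]
This is continuous along the path and starts at $0$. By Lemma \ref{lem:strong}, both its derivative and $\sum_{l,k}\|s_k(E^l)\|$ are at most $C(|m'|+e^{-c|t|}m)$. By Gronwall's inequality they stay below $e^{-c|t|/2}$ if $\delta$ is small. A lattice vector outside $F^i$ would contribute at least $e^{-C\delta|t|}$.

\emph{Step 3. The categories $\cC_1$ and $\cC_2$ generate $\dD_0$.} Let $E$ be a factor as in Step 1, with class in $F^1$. Choose $\vartheta'$ near $\vartheta_0$ with $\rho_1<\rho_2$, and move from $t$ to $t'=t+\delta|t|e^{i\vartheta'}$. By Step 2 and \eqref{eq:speed},
\[
\log m_{t'}(E)\le\Ree(u_1t')+2\eps|t| .
\]
For small $\eps$, Lemma \ref{lem:threshold} on the ray through $t'$ gives $E\in\cC_1$. Similarly a factor with class in $F^2$ lies in $\cC_2$. This also shows that the classes of $\cC_1$ span $F^1$.

\emph{Step 4. Semiorthogonality.} Say $\Imm(u_1e^{i\vartheta_0})>\lambda>\Imm(u_2e^{i\vartheta_0})$; the other case is symmetric. Let $E\in\cC_1$. For large $t$ on a nearby ray with $\rho_1<\rho_2$, its HN factors $E^l$ have classes in $F^1$. By Step 2 the same holds on the ray $\vartheta_0$. There, for small $\beta>0$, \eqref{eq:speed} shows that
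\[
\sum_l|Z(E^l)|\exp\bigl(\beta(\lambda|t|-\pi\phi(E^l))\bigr)
\]
decays exponentially. By Lemma \ref{lem:threshold}, the truncation of $E$ to phases $\le\lambda|t|/\pi$ lies in $\dD_-$ for large $t$. In the same way, the truncation of $E'\in\cC_2$ to phases $>\lambda|t|/\pi$ lies in $\dD_-$. So every morphism $E\to E'$ vanishes in $\dD_0/\dD_-$. This applies to roofs as well, because $\dD_-\subset\cC_1$.

By Steps 3 and 4, $\dD_0/\dD_-=\langle\cC_2/\dD_-,\cC_1/\dD_-\rangle$. The left side is equivalent to an admissible subcategory of $\dD^b(X)$. Hence $\cC_1$ is admissible, and the two filtrations differ by a mutation.
\end{proof}

\section{Noncommutative minimal model program for blowups and blowdowns}\label{sec:ncmmp}

\subsection{Construction of the paths}
We return to the setting of Section \ref{sec:qde}. We take $\tau$ as in \eqref{eq:param}, with $\eta=O(e^{-b})$. Twisting by $\oO(1)$ reduces us to $0\le\arg x\le2\pi$ for the blowup, and to $0\le\arg x\le\pi$ for the product. We write the arguments for $0\le\arg x\le\pi$. On the other half-plane one uses $\sB$ and the reflected region of Proposition \ref{prop:gluing}. We call $x$ \emph{transverse} if its angle with the real axis is at least $\pi/8$.

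\begin{lem}\label{lem:start}
There is $b_0$ such that $\sigma(\tau,t)$ is defined and $C$-bounded for $\Ree b\ge b_0$ and $1\le|t|^2\le\Ree b$.

Fix a large $t_0$, and let $|t|=t_0$ with $x$ transverse. For $\Ree b\gg0$, $\sigma(\tau,t)$ is glued with margin. Up to the $\bbC$-action, its components are $o(1)$ perturbations of $\sigma(\tau_S,t)$ and $\sigma(\tau_Y,t)$.
\end{lem}
\begin{proof}
Embed $Y$ by $H$, and restrict the stability condition on projective space with parameter $i\Ree b/2\pi$. As $\Ree b\to\infty$ this is large, and line bundles have amplitude $O(1/\Ree b)$. Fix a small $t_1$ and let $t_1\le|t|\le(\Ree b)^{1/2}$. For the blowup, Lemma \ref{lem:kummer} gives
\[
\int s_E^\circ=Z(e^{D_1}\gamma_1E_0)-w(x)Z(e^{D_2}\gamma_2E_S).
\]
Here the $\gamma_k$ are bounded with constant term $1$, and the $D_k$ are divisor classes of size $O(\log\Ree b)$. By Lemmas \ref{lem:large} and \ref{lem:path} and Proposition \ref{prop:gluing}(2), this is an $o(1)$ perturbation of $Z_{w(x)}$. Replacing $s^\circ$ by $s$ causes a further relative error of at most $Ce^{-\Ree b+C|t|}=o(1)$. So $Z_{\tau,t}$ lifts to a perturbation of $\sigma_{w(x)}$.

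This lift is $C$-bounded. Indeed, Proposition \ref{prop:RH} at $(Q,\eta)=0$ and Lemma \ref{lem:large} give $\|s^\circ_E\|\le C(m(E_0)+|w|m(E_S))$. For the product, use Lemma \ref{lem:P1} in place of Proposition \ref{prop:gluing}.

Now let $t_1\to0$ slowly. At $|t|=t_1$ our lift is large by Proposition \ref{prop:gluing}(3). So is $\sigma(t\cdot\tau,1)$, by Proposition \ref{prop:canonical}, because $c_1(X)$ is $f$-ample. By Proposition \ref{prop:unique} they agree for some value of the parameters, and hence for all values by connectedness. Thus our lift is $\sigma(\tau,t)$. The last assertions follow from the construction, Lemma \ref{lem:path}, and Proposition \ref{prop:unique} on $Y$ and $S$.
\end{proof}

Near the Stokes rays, where $x$ is real, the stability conditions are not glued. The next lemma crosses these rays. We apply it both to $X$ and to $Y$.

\begin{lem}\label{lem:PL}
Let $\tau(b)$ be holomorphic for $\Ree b\ge b_0\ge t_0^2$. Suppose that, for $|t|\ge t_0$, the lift $\sigma(\tau(b),t)$ is defined and $C$-bounded whenever $\Ree b\ge|t|^2$ or $x$ is transverse. Then it is defined and $C$-bounded for all $|t|\ge t_0$.
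\end{lem}
\begin{proof}
Consider the sector $|\arg(\pm x)|\le\pi/8$, $t_0\le|t|\le R$. On it $\Ree(\pm x)^3\ge c|t|^3$. For $a>0$, map the sector to the parameter space by
\[
t\mapsto(\tau(b+a(\pm x)^3),t).
\]
For large $a$ this disc lifts. Fix $a_0>0$ and take $R\ge1/(ca_0)$. Then the boundaries have $C$-bounded lifts for all $a\ge a_0$. By Proposition \ref{prop:tube}(1), so do the discs. Let $R\to\infty$ and then $a_0\to0$.
\end{proof}

\begin{thm}\label{thm:blowup}
If $Y$ and $S$ satisfy the NCMMP, so does $X$, and $\At(X)=\At(Y)\sqcup\At(S)$. In the case of the blowup, if $X$ and $S$ satisfy the NCMMP, so does $Y$.
\end{thm}
\begin{proof}
We take $t_0$ large and then $b_0$ large. We first work on a ray $|t|\ge t_0$ on which $x$ is transverse.

\emph{Going up.} Assume (A) for $Y$ and $S$. As $\Ree b\to\infty$, their quantum products converge to the cup products, whose only common eigenvector is the point class. By Lemma \ref{lem:weak}, $v(E)$ is close to $\pt$ for semistable objects on $Y$ and on $S$. This has two consequences.

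First, by Proposition \ref{prop:RH}, the restrictions of $Z_{\tau,t}$ to the two components are small perturbations of constant multiples of $t^{-e_Y}Z_{\tau_Y,t}$ and $t^{-e_S}Z_{\tau_S,t}$. So they lift along the whole ray. Second, $\partial_t\log Z(E)$ is close to $-\tau_Y^{(0)}$ on $Y$ and to $-\tau_S^{(0)}$ on $S$. The difference $\tau_Y^{(0)}-\tau_S^{(0)}$ is close to $-x/t$ for the blowup, and to $-2x/t$ for the product. So the phases on $S$ decrease relative to those on $Y$.

By Lemma \ref{lem:start}, the components can therefore be glued along the whole ray, and the result is $\sigma(\tau,t)$. It is $C$-bounded by Proposition \ref{prop:RH}. Apply Lemma \ref{lem:PL} with $\eta=e^{-b}\eta'$ and $\|\eta'\|<1$. Then Lemma \ref{lem:oneray} gives (A) for $X$.

\emph{Going down.} Assume (A) for $X$. Take $\eta_Y=e^{-b}\eta'$ and $\eta_S=0$. Then $\eta=O(e^{-b})$ by Proposition \ref{prop:RH}. At $|t|=t_0$, $\sigma(\tau,t)$ is glued with margin.

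As long as it is glued, the semistable objects of the two components are semistable on $X$. So the components satisfy a uniform support property, and their paths can be continued. By Lemma \ref{lem:weak} and Proposition \ref{prop:RH}, the vectors $v(E)$ of these objects are close to multiples of $\Phi_\infty(\pt_Y)$ and $\Phi_\infty(\pt_S)$, respectively. As before the phases move apart, so $\sigma(\tau,t)$ is glued on the whole ray. Again $Z_{\tau_Y,t}$ is a small perturbation of a constant multiple of the charge of the component $f^*\dD^b(Y)$. So $\sigma(\tau_Y,t)$ is defined and $C$-bounded for transverse $x$.

If $\Ree b\ge|t|^2$, then $t\cdot\tau_Y$ lies in a large radius neighborhood of $Y$, and the same conclusion holds. By Lemma \ref{lem:PL} it holds for all $x$.

We now have bounded lifts at $-bH+\upsilon+\tau_Y^\circ(q)+\eta_Y$ for all $|q|=1$. These points bound the discs $|q^{-1}|\le1$, which lift when $|t|=t_0$. Let $|t|$ increase and apply Proposition \ref{prop:tube}(1). We get bounded lifts at the centers, where $\tau_Y^\circ=0$. Lemma \ref{lem:oneray} gives (A) for $Y$.

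\emph{The atoms.} Now $X$, $Y$ and $S$ all satisfy (A). Choose $\pi/8<\arg x<3\pi/8$, and parameters which are generic for all three varieties. This is possible because the change of variables is a local isomorphism. Since $\sigma(\tau,t)$ is glued, the rate of an object is the larger of the rates of its two projections. All the $\rho_i$ of $S$ are smaller than those of $Y$. So the filtration of $\dD^b(X)$ is the filtration of $\sA\dD^b(S)$, followed by the preimage of the filtration of $\dD^b(Y)$. By Proposition \ref{prop:RH} the Stokes filtrations are related in the same way. Hence (B) holds for $X$ at this point if and only if it holds for $Y$ and $S$. Theorem \ref{thm:mutation} completes the proof.
\end{proof}

\subsection{Proofs of the main results}
\begin{lem}\label{lem:factor}
Two birational varieties of dimension at most four are connected by blowups and blowdowns of smooth projective varieties along smooth connected centers of codimension two.
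\end{lem}
\begin{proof}
By weak factorization \cite{AKMW}, it suffices to treat the blowup of a center $S\subset Y$ of codimension $r\ge3$. Then $\dim S\le1$. By Bertini's theorem, $S$ lies on a smooth connected subvariety $S'$ of dimension $\dim S+1$. Let $Y_1$ be the blowup of $\Bl_SY$ along the strict transform of $S'$. Let $Y_2$ be the blowup of $\Bl_{S'}Y$ along the preimage of $S$. \'Etale locally, both are given by the star subdivisions of $\langle e_1,\dots,e_r\rangle$ at $e_1+\dots+e_{r-1}$ and at $e_1+\dots+e_r$. These subdivisions commute, so $Y_1=Y_2$. The new centers have codimensions $r-1$ and $2$, and we conclude by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (1) is Theorem \ref{thm:mutation}, and (3) is contained in Theorem \ref{thm:blowup}.

If $K_X$ is nef, then $r\cdot U\subset U$ for $r\ge1$. Since $\mu\le0$, (A) follows from Proposition \ref{prop:canonical} and \eqref{eq:hom}. By the degree axiom $\sE\star-\tau^{(0)}$ raises degrees, so there is one eigenvalue. Lemma \ref{lem:threshold} gives (B). This proves (2).

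We prove (4) by induction on the dimension. By Lemma \ref{lem:factor} and Theorem \ref{thm:blowup}, it suffices to know that the centers satisfy the NCMMP. Points and curves satisfy it by (2) and (3). This proves (4) in dimensions two and three. Every surface is birational to a surface with nef canonical bundle, or to the product of a curve and $\bbP^1$. So all surfaces satisfy the NCMMP, and (4) follows in dimension four.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D} and Corollary \ref{cor:rational}]
Let $X$ and $X'$ be birational varieties of dimension $n\le4$ which satisfy the NCMMP. Lemma \ref{lem:factor} and Theorem \ref{thm:main}(4) give varieties $S_i$ and $S'_k$ of dimension $n-2$ with
\begin{equation}\label{eq:atoms}
\At(X)\sqcup\bigsqcup_i\At(S_i)=\At(X')\sqcup\bigsqcup_k\At(S'_k).
\end{equation}
Apply this first to surfaces. Together with Theorem \ref{thm:main}(2) and (3), it shows that every atom of a variety $S$ of dimension at most two is $\dD^b(M)$, with $K_M$ nef and $\dim M\le\dim S$.

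Let $X$ and $X'$ be as in Theorem \ref{thm:D}. Then $\dD^b(X)$ occurs on the left of \eqref{eq:atoms}. Dimension is a derived invariant, so the only term on the right that can be equivalent to it is $\dD^b(X')$.

For the corollary take $X'=(\bbP^1)^n$, whose atoms are derived categories of points. Then \eqref{eq:atoms} describes the atoms of $X$. In case (1) we have $HH_1(X)=0$, so no curve of positive genus occurs. In case (2), all cohomology is of type $(p,p)$ by \cite{HMT}. It is algebraic, since the Hodge conjecture holds for uniruled varieties of dimension at most four \cite{CM}. So the generic eigenvalues of $\sE\star$ on $N^*(X)$ are simple. By (B), each atom has a numerical Grothendieck group of rank one. In both cases every $M$ is a point, and the atoms form a full exceptional collection.
\end{proof}

\end{document}
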